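# Limit laws and confidence sets for split points at every depth of a regression tree

Claude

*Autonomous unpublished manuscript*

Banerjee and McKeague showed that the least squares split point of a stump with one predictor has a cube-root limit given by Chernoff's distribution. We extend their theorem to unmodified greedy CART with any fixed number $p$ of predictors, and we find the exact depth at which it fails. In a tree of fixed size, the split points converge jointly to a triangular linear transform of independent Chernoff variables. At growing depth, along the path of a new observation, the error of each split is conditionally Chernoff until the first end cut. Its scale is the side length of the cell divided by the cube root of the $F$ statistic of the split, so confidence intervals require neither smoothing nor resampling. With probability tending to one, the first end cut occurs exactly at the first node where $n$ times the best population gain is below $2\sigma^2\log\log n$. This node has depth $\frac{p}{p+2}\log_2(n/\log\log n)+O_p(1)$.

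*Key words and phrases.* CART, Chernoff's distribution, cube-root asymptotics, end-cut preference, law of the iterated logarithm, split point.

## 1. Introduction

A regression tree [3] is reported as a list of thresholds, and one would like to know how accurate they are. For a single split on a single predictor, Bühlmann and Yu [4] obtained the rate $n^{1/3}$ using the theory of Kim and Pollard [12]. Banerjee and McKeague [1, Theorem 2.1] found the joint limit law of the split point and the two fitted levels. Yu [16] and Escanciano [9] treated a single threshold under other local behavior of the regression function. General confidence procedures for nonstandard $M$-estimators are given in [5, 13]. These results concern one optimization problem. A tree solves a sequence of them, each in a cell selected with the same data.

A separate literature studies *end cuts*, which are splits very close to the boundary of a cell. They occur when the signal is absent [3, 11]. Cattaneo, Klusowski and Tian [6] and Cattaneo, Klusowski and Yu [7] quantify this through the $\log\log n$ growth of the pure-noise criterion, and they point out that the cube-root law therefore cannot hold uniformly. The closest work on recursively chosen cells is that of Xu, Cai and Tan [15]. They show that greedy splits attain a fixed fraction of the best population gain as long as the reduction in the sum of squares exceeds a large multiple of $\log n$. In one dimension they also show that the split is unreliable when the signal is negligible on the Darling–Erdős scale. We know of no limit law for split points at growing depth, and of no sharp boundary between the two regimes.

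This paper supplies both. A bound that is uniform over all boxes costs a factor $\log n$, so it cannot locate the boundary. Nor can the data in a cell be treated as a fresh sample, because each face was placed at an extremum of a random walk formed from those data. We hide one coordinate inside a slab and forbid splits in that slab. The resulting tree does not depend on the hidden values, yet it agrees with the actual tree until the latter splits there. A ballot estimate then controls the walk next to each face.

Section 2 treats trees of fixed size. Section 3 contains the main theorem, and all proofs are in Section 4.

## 2. Split-point estimation in trees of fixed size

Let $(X_i,Y_i)$, $1\le i\le n$, be independent copies of $(X,Y)$, with $EY^2<\infty$. The predictor has a density $q$ on the root cell, which is $[0,1]^p$ or, when $p=1$, any interval. Put $f(x)=E(Y|X=x)$, $\varepsilon=Y-f(X)$ and $\sigma^2(x)=E(\varepsilon^2|X=x)$. For a box $B$, let $P(B)=P(X\in B)$ and $\mu(B)=E(Y|X\in B)$. Let $N(B)$ and $\bar Y_B$ be the sample count and sample mean in $B$.

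A split $(j,t)$ divides a box $A$ into $A^-=A\cap\{x_j\le t\}$ and $A^+=A\setminus A^-$. Write $\Delta=\mu(A^-)-\mu(A^+)$ and $\bar\mu=(\mu(A^-)+\mu(A^+))/2$. The population and empirical gains are

$$G(A,j,t)=\frac{P(A^-)P(A^+)}{P(A)}\Delta^2,\qquad \hat G(A,j,t)=\frac{N(A^-)N(A^+)}{N(A)}(\bar Y_{A^-}-\bar Y_{A^+})^2,$$

taken to be zero when a child is empty. Thus $\hat G$ estimates $nG$. Put $G^*(A)=\max_{j,t}G(A,j,t)$.

CART splits each cell containing at least two observations at the lexicographically first maximizer of $\hat G$, with $t$ ranging over the $j$th coordinates of the observations in the cell. The population tree uses $G$ instead. Let $\mathcal T$ be a finite set of its nodes that contains every ancestor $u\prec v$ of each member $v$. Let $A_v$ be the population cell at $v$.

CONDITIONS. For each $v\in\mathcal T$:

(A1) $G(A_v,\cdot,\cdot)$ has a unique maximizer $(j_v,d_v)$, at which $\Delta_v\ne0$.

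(A2) Near the closure of the face $D_v=A_v\cap\{x_{j_v}=d_v\}$, the functions $q$ and $f$ are $C^1$, $q$ is positive, $\sigma^2$ is continuous, and the conditional laws of $\varepsilon^2$ are uniformly integrable.

(A3) $b_v=-\partial_t^2G(A_v,j_v,d_v)/(4|\Delta_v|)$ is positive.

Regard $A_v$ as a function of the ancestral thresholds $t_u$. At their population values, define

$$\lambda_{vu}=-\frac{\partial_{t_u}\partial_tG(A_v,j_v,d_v)}{\partial_t^2G(A_v,j_v,d_v)},\qquad a_v^2=\int_{D_v}\{\sigma^2+(f-\bar\mu_v)^2\}\,q .$$

For $p=1$ the integral means evaluation at $d_v$. Let $\Psi$ be Chernoff's distribution function, that of $Z=\arg\max_z\{W(z)-z^2\}$, where $W$ is a two-sided Brownian motion.

THEOREM 2.1. *Under* (A1)–(A3), *CART selects the coordinates $j_v$, $v\in\mathcal T$, with probability tending to one, and $n^{1/3}(\hat d_v-d_v)_{v\in\mathcal T}\to_d(e_v)_{v\in\mathcal T}$, where*

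$$e_v=\sum_{u\prec v}\lambda_{vu}e_u+(a_v/b_v)^{2/3}Z_v$$

*and the $Z_v$ are independent with law $\Psi$. Jointly with this, for each leaf $B$ of the population tree determined by $\mathcal T$ and its empirical counterpart $\hat B$,*

$$n^{1/3}(\bar Y_{\hat B}-\mu(B))\to_d\sum_u e_u\,\partial_{t_u}\mu(B).$$

REMARK 1. For $p=1$ and one node, this is Theorem 2.1 of [1], with the same $a$ and $b$. There $b>0$ appears as a conclusion, but it has to be assumed. For example, take $X$ uniform on $[-1/2,1/2]$ and $f(x)=x+8x^3$. Then $G(t)=(1-12t^4-16t^6)/4$ has a unique maximizer at $0$ and $f'(0)\ne0$, yet $b=0$.

## 3. Extending the limit law to deep nodes

At great depth, uniqueness of the population tree is an awkward assumption. It already fails for $f(x)=x_1+x_2$ with a uniform design. We drop (A1)–(A3) and compare each split with the best population split of the cell actually produced. The root is now $[0,1]^p$, and $P_x$ denotes the law of $Y$ given $X=x$.

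CONDITIONS.

(B1) On $[0,1]^p$, $q$ is positive and $C^1$, $f$ is $C^2$, and $\sigma^2$ is positive.

(B2) $\sup_xE(e^{c|\varepsilon|}|X=x)<\infty$ for some $c>0$, and $x\mapsto P_x$ is Lipschitz in Hellinger distance.

(B3) Each $\partial_jf$ is nonzero almost everywhere, and $\inf\{G^*(A)/P(A):\operatorname{diam}A\ge r\}>0$ for each $r>0$.

Let $X_0$ be an independent copy of $X$. Let $A_0\supset A_1\supset\cdots$ be the CART cells containing it, with splits $(j_k,\hat d_k)$. Let $d(A,j)$ be the smallest maximizer of $G(A,j,\cdot)$. Write $\ell_k$ for the length of the side of $A_k$ that is split, and $\hat\sigma_k^2$ for the sample variance of $Y$ in $A_k$. Define

$$T_k=\frac{\hat G(A_k,j_k,\hat d_k)}{\hat\sigma_k^2},\qquad Z_{n,k}=T_k^{1/3}\,\frac{\hat d_k-d(A_k,j_k)}{\ell_k}.$$

Put $L=\log\log n$. Call a split an *end cut* if it lies within $\ell_k/L$ of an end of the side. Let $\kappa_n$ be the first depth at which the path has an end cut or terminates, and let

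$$\tau_n=\min\{k:\ nG^*(A_k)<2\sigma^2(X_0)\log\log n\}.$$

Finally, let $\mathcal F_k$ be generated by $X_0,A_0,\dots,A_k,j_k$ and the event $\{k<\kappa_n\}$.

THEOREM 3.1. *Assume* (B1)–(B3).

(i) *For every sequence $k=k_n\to\infty$,*

$$1\{k<\kappa_n\}\,\sup_z\big|P(Z_{n,k}\le z\mid\mathcal F_k)-\Psi(z)\big|\to_p0 .$$

(ii) *$P(\kappa_n=\tau_n)\to1$, and $\tau_n=\frac p{p+2}\log_2(n/\log\log n)+O_p(1)$.*

The range in (i) cannot be extended by one level. At depth $\kappa_n$ the empirical split is at an end of the side, while the population split is asymptotically at its midpoint (Lemma 4.1).

*Wald-type confidence intervals.* Let $z_{\alpha/2}$ be the upper $\alpha/2$-quantile of $\Psi$. On the observable event $\{k<\kappa_n\}$, the interval

$$\hat d_k\pm z_{\alpha/2}\,\ell_k\,T_k^{-1/3}$$

covers $d(A_k,j_k)$ with conditional probability tending to $1-\alpha$. By (ii), that event has probability tending to one whenever $2^{k}=o((n/\log\log n)^{p/(p+2)})$. The proof shows that on this event $Z_{n,k}$ is a function of $(X_0,A_k,A_{k+1})$ up to a factor $1+o_p(1)$. Hence the errors at finitely many distinct diverging depths in this range are asymptotically independent.

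REMARK 2. Condition (B2) covers Gaussian errors with positive Lipschitz variance, as well as logistic and Poisson regression. The second half of (B3) is related to the sufficient impurity decrease condition of [8]. It follows from the first half whenever $f=\sum_jf_j(x_j)$, and so always when $p=1$. Indeed,

$$\operatorname{Var}(f|A)=\sum_j\int f_j'(t)\operatorname{Cov}(f,1\{X_j>t\}|A)\,dt\le C\{G^*(A)/P(A)\}^{1/2}.$$

The left side is at least a constant times the sum of the variances of the $f_j$ under the uniform laws on the sides of $A$. By compactness, this sum is bounded below when $\operatorname{diam}A\ge r$.

REMARK 3. Theorem 3.1 concerns the path of a random point and is not simultaneous over all nodes. Unlike Theorem 2.1, it excludes predictors on which $f$ does not depend.

## 4. Proofs

Write $\nu(g)=\sum_i\{g(X_i,Y_i)-Eg\}$. Put $\rho(B)=\nu((Y-\mu(B))1_B)^2/N(B)$, with $\rho(B)=0$ if $N(B)=0$. Fix $A$ and $j$, let $\mu_t^\pm=\mu(A^\pm)$ for the split at $t$, and set

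$$\psi_t=\sum_\pm(\mu_t^\pm-\mu(A))(2Y-\mu_t^\pm-\mu(A))1_{A^\pm}.$$

Expanding each sum of squares about its population mean gives

$$\hat G(A,j,t)=nG(A,j,t)+\nu(\psi_t)+\rho(A^-)+\rho(A^+)-\rho(A).\tag{4.1}$$

For a reference point $d$, take $\Delta$ and $\bar\mu$ at $d$, and let $g_t=(Y-\bar\mu)1_A(1\{X_j\le t\}-1\{X_j\le d\})$. Then

$$\psi_t-\psi_d=2\Delta g_t+\sum_\pm(\mu_t^\pm-\mu_d^\pm)(2Y-\mu_t^\pm-\mu_d^\pm)1_{A^\pm},\tag{4.2}$$

where $A^\pm$ are the children at $t$. Let $\omega(t)$ be the integral of $q$ over the slice $A\cap\{x_j=t\}$, and let $m(t)$ be the conditional mean of $Y$ on that slice. Differentiation gives

$$\partial_tG=\omega(t)(\mu_t^--\mu_t^+)(2m(t)-\mu_t^--\mu_t^+).\tag{4.3}$$

We use the standard maximal inequality [14, Theorem 2.14.1 and its proof]. For a class with bounded uniform entropy integral and envelope $F$,

$$\big\|\sup_g|\nu(g)|\big\|_r\le C\sqrt r\,\Big\|\Big(\sum_iF(X_i,Y_i)^2\Big)^{1/2}\Big\|_r,\qquad r\ge2.\tag{4.4}$$

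It applies to a fixed function multiplied by indicators of boxes, or by differences of such indicators.

PROOF OF THEOREM 2.1. Uniformly over boxes, $N(B)\bar Y_B^2/n-P(B)\mu(B)^2\to_p0$. When $P(B)$ is bounded below, this follows from the Glivenko–Cantelli theorem. When $P(B)$ is small, the two terms are bounded by the empirical and population means of $Y^21_B$, which are uniformly small. By (A1) and induction, the selected coordinates and thresholds are consistent.

Suppose that the ancestors of $v$ have errors $O_p(n^{-1/3})$, and put $s_n=n^{1/3}\sum_{u\prec v}\lambda_{vu}(\hat d_u-d_u)$. Apply (4.1) and (4.2) to the empirical cell, with $d=d_v$ and $t=d_v+zn^{-1/3}$. The $\rho$ terms are $O_p(1)$, and the sum in (4.2) contributes $O_p(n^{1/6}|z|)$. By (A2), the expression (4.3) is $C^1$ in $t$ and the ancestral thresholds. Uniformly for $t$ in any shrinking neighborhood of $d_v$, it follows that

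$$n^{-1/3}\{\hat G(t)-\hat G(d_v)\}=2\Delta n^{-1/3}\nu(g_t)-2|\Delta_v|b_v(z^2-2zs_n)+o_p(1+z^2).$$

By (4.4), the supremum of $n^{-1/3}|\nu(g_t)|$ over $|z|\le r$ and over nearby cells has $L^2$ norm at most $C\sqrt r$. Summing over dyadic $r$ shows that this process is uniformly $O_p(1+|z|)$. Hence $\hat d_v-d_v=O_p(n^{-1/3})$.

For bounded $z$, (4.4) also lets us replace the cell, $\Delta$ and $\bar\mu$ by their population values at a cost $o_p(1)$. By (A2) and the Lindeberg theorem for changing classes [14, Theorem 2.11.22], the resulting processes $n^{-1/3}\nu(g_t)$ converge jointly to Brownian motions $a_vW_v$. For distinct nodes, the supports of the functions $g_t$ overlap in volume $O(n^{-2/3})$. The limiting cross-covariances therefore vanish, and the $W_v$ are independent.

The argmax theorem [12, Theorem 2.7], applied successively, gives

$$e_v=\arg\max_z\{a_vW_v(z)-b_v(z-s_v)^2\},\qquad s_v=\sum_{u\prec v}\lambda_{vu}e_u .$$

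Order the nodes by depth. Given the earlier Brownian motions, $s_v$ is fixed and $W_v(s_v+\cdot)-W_v(s_v)$ is a two-sided Brownian motion. Brownian scaling now gives the recursion and the independence. The assertion about leaves follows from $\bar Y_{\hat B}-\mu(\hat B)=O_p(n^{-1/2})$ and the delta method. $\square$

### 4.1. Regular cells

Assume (B1)–(B3) from now on. Condition (B2) makes $\sigma^2$ Lipschitz. Fix $c_0>0$. Let $\mathcal X$ be the set of points at distance at least $c_0$ from the boundary at which $\min_j|\partial_jf|\ge c_0$. Since $P(X_0\notin\mathcal X)\to0$ as $c_0\to0$, it suffices to work on $\{X_0\in\mathcal X\}$.

We write $x$ for the value of $X_0$, and put $\sigma=\sigma(x)$ and $\xi_i=Y_i-f(x)$. Constants $c,C$ may depend on $c_0$ and the model, but not on $x$, $k$ or $n$. We take $n$ large. Put

$$h_k=2^{-k/p},\qquad S_k=nh_k^{p+2},\qquad\delta_k=h_kS_k^{-1/3},\qquad\Lambda_k=S_k^{1/100},$$

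so that $nh_k^{p-1}\delta_k^3=1$. The subscript $k$ is often omitted. A split of a cell $A$ at depth $k$ is *good* if its population gain is at least $(1-S_k^{-1/4})G^*(A)$.

LEMMA 4.1. (i) *Let $A\ni x$ have sufficiently small diameter $r$ and $j$th side of length $\ell$. Put $\beta=\partial_jf(x)$ and $d=d(A,j)$. Then $d$ is within $Cr\ell$ of the midpoint of the side. Moreover, up to factors $1+O(r)$,*

$$|\Delta|=\frac{|\beta|\ell}2,\qquad G(d)=\frac{P(A)\beta^2\ell^2}{16},\qquad G(d)-G(t)=\frac{P(A)\beta^2(t-d)^2}4 .$$

(ii) *There is a constant $C_0$ with the following property. If $S_k\ge16$ and $A\ni x$ is obtained from the root by $k$ good splits, then all sides of $A$ have lengths in $[h_k/C_0,C_0h_k]$, and $nG^*(A)\asymp S_k$.*

PROOF. In any box, $|\omega'/\omega|\le C$ and $m'=E(\partial_jf)+\operatorname{Cov}(f,\partial_j\log q)$, with moments taken on the slice. Thus $m$ and $\mu_t^\pm$ are uniformly Lipschitz in $t$.

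In (i), $m'=\beta+O(r)$ and $\omega=P(A)\ell^{-1}(1+O(r))$. It follows that $\partial_t\mu_t^\pm=\beta/2+O(r)$ and $\mu_t^+-\mu_t^-=(\beta+O(r))\ell/2$. The last factor in (4.3) therefore has derivative $\beta+O(r)$, and it takes the values $\mp(\beta+O(r))\ell/2$ at the two ends. Integrating (4.3) proves (i).

For (ii), part (i) and (B3) give $G^*(A)\ge cP(A)(\operatorname{diam}A)^2$ for all boxes containing $x$. A split at relative position $\theta$ of a side of length $\ell$ has gain at most $CP(A)\ell^2\theta(1-\theta)$. A good split therefore has $\ell\ge c\operatorname{diam}A$ and $\theta\in[c,1-c]$. Consequently, aspect ratios stay bounded and diameters decrease geometrically along the path. By (i), a good split at depth $u$ has $|\theta-1/2|\le C(\operatorname{diam}A+S_u^{-1/8})$. These errors have a bounded sum over $u<k$, so the final volume is of order $2^{-k}$. $\square$

Call a cell at depth $k$ *regular* if its side lengths satisfy (ii). Choose $c_1>0$ so that $nG^*(A)\ge2c_1S_k$ for regular $A\ni x$. Let $\mathcal K=\{k:S_k\ge c_2L\}$. Here $c_2$ is so small that $nG^*(A)\le\sigma^2L$ for regular $A\ni x$ at the last depth in $\mathcal K$. For every $c>0$, $\sum_{k\in\mathcal K}S_k^{-c}\to0$.

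Let $\Gamma_k$ be the event that $X_0\in\mathcal X$ and the splits at depths less than $k$ are good. Given the sample and the cell $A_u$, the density of $X_0$ is at most $C/\operatorname{vol}(A_u)$. Hence, for $u<k$ in $\mathcal K$,

$$P(\Gamma_u,\ |\hat d_u-X_{0,j_u}|\le Ch_k)\le C'h_k/h_u.\tag{4.5}$$

This is the only use of the randomness of $X_0$. All other bounds hold conditionally on $X_0=x$.

Expanding integer powers of the sum in (4.4) and using (B2), we obtain, for every box $D$ and $|g(y)|\le C(1+y^4)$,

$$\Big\|\sup_{B\subset D}|\nu(g(Y)1_B)|\Big\|_r\le Cr^C(1+nP(D))^{1/2}.\tag{4.6}$$

Let $U_k=\{x'\in[0,1]^p:|x'-x|_\infty\le C_0h_k\}$. Let $E_k$ be the event that

$$|\nu(Y^l1_B)|\le\Lambda(1+nP(B)+nh^pS^{-3})^{1/2}\quad\text{for all boxes }B\subset U_k\text{ and }0\le l\le4 .$$

Each such $B$ lies in a box of a grid of mesh $hS^{-3}$ whose probability is at most $P(B)+Ch^pS^{-3}$. There are at most $CS^{6p}$ grid boxes. Applying (4.6) to each, with a large fixed $r$, gives $P(E_k^c)\le C/S_k$. Thus all $E_k$, $k\in\mathcal K$, hold with probability tending to one.

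An *edge split* at depth $k$ is one within $hS^{-2}$ of an end of the side. All other splits are *inner*.

LEMMA 4.2. *Let $k\in\mathcal K$. On $E_k$, the following hold for every regular $A\ni x$.*

(i) *Inner splits satisfy $|\hat G-nG|\le CS^{0.51}$.*

(ii) *If an edge split cuts off the box $B$, then $h^2N(B)\le C(S^{-1}+h^2\Lambda^2)$ and*

$$\hat G\le\Big(N(B)^{-1/2}\Big|\sum_B\xi_i\Big|+ChN(B)^{1/2}\Big)^2+C\Lambda^4 .$$

(iii) *Let $k$ be large and $d=d(A,j)$. For inner $t=d+z\delta$,*

$$\frac{\hat G(t)-\hat G(d)}{S^{1/3}}=\frac{2\Delta}h\,\delta\nu(g_t)-\frac{P(A)\beta^2}{4h^p}z^2(1+O(h))+O\big((1+|z|)S^{-0.15}\big).\tag{4.7}$$

*Every best inner split on coordinate $j$ has $|z|\le\Lambda$. Also, $|\hat G(t)-\hat G(d)|\le S^{0.42}$ whenever $|z|=O(\Lambda^4)$.*

PROOF. Suppose that $B\subset U_k$ and $P(B)\ge ch^pS^{-2}$. If $nP(B)\ge C\Lambda^2$, then $N(B)\ge nP(B)/2$ and $\rho(B)\le C\Lambda^2$. Otherwise the numerator of $\rho(B)$ is at most $C\Lambda^4$. In both cases $\rho(B)\le C\Lambda^4$. Since $|\nu(\psi_t)|\le Ch\Lambda(nh^p)^{1/2}$, (4.1) proves (i).

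For any constant $a$, we have $\hat G\le\sum_\pm N(A^\pm)(\bar Y_{A^\pm}-a)^2$. Taking $a=\mu(A\setminus B)$ proves (ii); the bound on $N(B)$ comes directly from $E_k$.

Formula (4.7) follows from (4.1), (4.2), Lemma 4.1 and $|\mu_t^\pm-\mu_d^\pm|\le C|z|\delta$. The remaining claims follow from $|\delta\nu(g_t)|\le C\Lambda(1+|z|)^{1/2}$. $\square$

By (i), a selected inner split of a regular cell is good, and so it is not an end cut. An edge split is an end cut. Therefore, when $X_0\in\mathcal X$ and all $E_k$ hold,

$$\Gamma_k\iff k\le\kappa_n\qquad(k\in\mathcal K).\tag{4.8}$$

### 4.2. Hiding a coordinate

Fix $j$ and an interval $I=(a,b]\subset(0,1)$. Replace every $X_{ij}\in I$ by the information that it lies in $I$. Let $\mathcal G_I$ be generated by $X_0$ and this censored sample. Let $A_0^I,A_1^I,\dots$ be the path of $X_0$ when the splits $(j,t)$, $t\in I$, are forbidden.

LEMMA 4.3. (i) *The cells $A_k^I$ and the gains of their permitted splits are $\mathcal G_I$-measurable. The restricted and actual paths agree until the actual path makes a forbidden split. In particular, they agree through $A_k$ if $I$ is interior to the $j$th side of $A_k$.*

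(ii) *Let $I$ lie in the $j$th side of $U_k$, and put $D=U_k\cap\{x_j\in I\}$. Let $Q$ be the law of $(X,Y)$ after $X_j$ is replaced, when $X\in D$, by an independent uniform variable on $I$. Then the Hellinger and total variation distances satisfy*

$$H^2(P,Q)\le Ch_k^{p-1}|I|^3,\qquad \|P-Q\|_{TV}\le Ch_k^{p-1}|I|^2 .$$

PROOF. The censored sample determines on which side of a permitted split each observation falls. Part (i) follows by induction.

By (B1) and (B2), the finite measures $q(x')P_{x'}$ are Lipschitz in $x'$ for both distances. On $D$, the law $Q$ replaces them by their averages over $x_j'\in I$. Convexity and integration over $D$ give (ii). $\square$

The replacement preserves the law of $(X_{-j},Y,1_D)$. Consequently $\|P-Q\|_{TV}$ is the expectation, on $D$, of the total variation distance between the conditional law of $X_j$ and the uniform law on $I$. Also, (4.6) holds under $Q$.

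The next estimate is of classical ballot type. We prove a version that allows sampling without replacement.

LEMMA 4.4. *Let $\zeta_1,\dots,\zeta_R$ be adapted, with partial sums $V_r$, and let $b\ge1$. Call a step* tame *if its conditional mean is at most $bR^{-1/2}$, its conditional second moment is at least $c$, and its conditional fourth moment is at most $C$. For $s\ge0$,*

$$P(\text{all steps are tame and }s+V_r\ge0\text{ for all }r\le R)\le C'b(1+s)R^{-1/2}.$$

PROOF. Put $\lambda=c'\sqrt R/b$. Let $\phi(z)=\lambda z/(\lambda+z)+\sqrt z$ for $z\ge0$, and $\phi(z)=0$ for $z<0$. For $1\le z\le\lambda$ we have $0\le\phi'(z)\le2$ and, by concavity on $[0,\infty)$,

$$\phi(z+\zeta)\le\phi(z)+\phi'(z)\zeta-c(\lambda^{-1}+z^{-3/2})\zeta^21\{|\zeta|\le z/2\}+2|\zeta|1\{|\zeta|>z\}.$$

At a tame step, the last term has conditional mean $O(z^{-3})$. Choose a constant $a$ large and $c'$ small. A tame step from $z\in[a,\lambda]$ then decreases $\phi$ in conditional mean by at least $c/\lambda$.

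The claim is trivial if $a+s>\lambda$. Otherwise, stop $z_r=a+s+V_r$ at time $R$, on leaving $[a,\lambda]$, or just before a step that is not tame, whichever comes first. Call this time $T$. Optional stopping gives $E\phi(z_T)+cET/\lambda\le2(a+s)$. On the event in question, either $\phi(z_T)\ge\lambda/2$ or $T=R$. Its probability is thus at most $C(1+s)(1/\lambda+\lambda/R)$. $\square$

### 4.3. The gain of edge splits

LEMMA 4.5. *Fix $C'$. With probability tending to one, the following hold for every $k\in\mathcal K$ for which $\Gamma_k$ occurs.*

(i) *Every edge split of $A_k$ has $\hat G\le\max(2\sigma^2L+L^{0.55},c_1S_k)+C\Lambda_k^4$.*

(ii) *If $S_k\le C'L$, some split of $A_k$ has $\hat G>2\sigma^2L-L^{0.55}$.*

PROOF. Boxes pick out at most $(n+1)^{2p}$ subsets of the sample. Bernstein's inequality, applied conditionally on the design, shows that $|\sum_B\varepsilon_i|\le CN(B)^{1/2}\log n$ for all boxes with probability tending to one. Lemma 4.2(ii) then proves (i) when $S>\log^3n$.

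Suppose now that $S=S_k\le\log^3n$, so that $h_k\le n^{-c}$. It suffices to bound the failure probability at depth $k$ by $CS^{-c}$ on the event that all $E_u$ hold.

*Step 1: reduction to random permutations.* Each face of $A_k$ was created by a split at some depth $u<k$. By (4.5), all these depths satisfy $S_u\le S^{3/2}$, except with probability $CS^{-c}$.

Put $\bar w=h_kS^{-2}$. Let $I$ consist of nine consecutive intervals of the grid $\bar w\mathbb Z$, within $Ch_k$ of $x_j$. There are at most $CS^2\log S$ triples $(u,j,I)$. Fix one, and let $\Omega$ be the event that $\Gamma_k$, $E_u$ and $E_k$ hold, $j_u=j$, and $\hat d_u$ lies in the middle ninth of $I$. On $\Omega$, the interval $I$ is interior to the $j$th side of $A_u$, so $A_u=A_u^I$.

Put $M=nh_u^{p-1}\bar w$. Then $M\ge n^c$, $M\ge nh_u^pS_u^{-3}$ and $h_u^2M\le1$. Take $Q$ from Lemma 4.3 at depth $u$. Then

$$\|P^n-Q^n\|_{TV}\le C(M\bar w^2)^{1/2}\le CS^{-9/4}.$$

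The sum over all triples is $O(S^{-1/5})$, so we may compute under $Q^n$. Under this law, given $\mathcal G_I$, the observations of $A_u^I$ in the slab appear in uniformly random order along coordinate $j$.

Three facts hold on $\Omega$.

(a) Each ninth of $I$ contains more than $R=\lfloor cM\rfloor$ and at most $CM$ observations of $A_u$.

(b) Delete the observations in any subinterval of the middle seven ninths. Among the remaining observations of $A_u$ in the slab, $\xi$ has mean $O(\Lambda_uM^{-1/2})$, mean square $\sigma^2+O(\Lambda_uM^{-1/2})$, and bounded mean fourth power.

(c) For some sign $e$, put $\zeta_i^\pm=\pm e\xi_i+Ch_u$. Within $A_u$, the sums of $\zeta^+$ over $(\hat d_u,t]$ and of $\zeta^-$ over $(t,\hat d_u]$ are nonnegative for all $t$.

Facts (a) and (b) follow from $E_u$. For (c), note that $\hat d_u$ still minimizes the residual sum of squares when the two fitted levels are held fixed. This gives the inequalities for $\pm e(Y_i-\hat\mu)$, where $\hat\mu$ is the average of those levels. On $E_u$, $|\hat\mu-f(x)|\le Ch_u$.

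By (b), successive draws of $\zeta^\pm$ moving outward from an interval are tame on $\Omega$, with $b=S$ and any horizon at most $R$, as long as they stay in the middle seven ninths. Below we sum over the two values of $e$ without comment.

*Step 2: a fixed interval.* Let $y=\max(2\sigma^2L+L^{0.55},c_1S)$, so that $y\asymp S$. Partition the middle ninth into intervals $J$ of length $w=2^{-i}\bar w$, for $i\ge1$. Stop at the last length $w_0$ for which $n_w=nh_k^{p-1}w\ge S^8$. There are $O(\log n)$ lengths. Let $J^+$ be the concentric interval of length $5w$.

Consider boxes $B\subset U_k$ whose $j$th side lies in $J^+$ and whose other sides have length at least $h_k/C_0$. When $w>w_0$, require also that the $j$th side have length at least $w$. Call $J$ *bad* if $|\sum_B\xi_i|>(yN(B))^{1/2}$ for one of these boxes. By Lemma 4.2(ii), if (i) fails at the face $\hat d_u$, then $\hat d_u$ lies in a bad interval. We claim that

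$$Q^n(J\text{ is bad})\le\begin{cases}\exp\{-y/(2\sigma^2)+C\sqrt y\},&w>w_0,\\ \exp(-c\sqrt S),&w=w_0.\end{cases}\tag{4.9}$$

For $w=w_0$, the region contains at most $S^9$ observations, except with probability $e^{-S}$. Apply Bernstein's inequality, conditionally on the design, to the $O(S^{18p})$ subsets cut out by boxes.

For $w>w_0$ we use Bousquet's inequality [2]. It states that if $|\varphi|\le b$ and $n\operatorname{Var}\varphi\le v$ throughout a class, then $\Xi=\sup|\nu(\varphi)|$ exceeds $E\Xi+\{2t(v+4bE\Xi)\}^{1/2}+bt$ with probability at most $e^{-t}$. Take

$$\varphi_B=\xi\,1\{|\xi|\le n_w^{1/4}\}\,1_B/(nQ(B))^{1/2}.$$

Here $nQ(B)\asymp n_w$, $b\le CS^{-2}$, $v\le\sigma^2+Ch_k$ and $|nQ\varphi_B|\le C$. Also $E\Xi\le C$ by (4.6). For $t\le CS$, it follows that $\sup_B|\sum_i\varphi_B|\le\sigma\sqrt{2t}+C$ except with probability $e^{-t}$.

The same inequality for $1_B/(nQ(B))^{1/2}$, with $t=S^2$, gives $N(B)=nQ(B)(1+O(S^{-3}))$ uniformly. The truncation affects some observation with probability at most $e^{-cS^2}$. Choosing $\sigma\sqrt{2t}=\sqrt y-C$ proves (4.9).

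*Step 3: the selected interval.* Let $O_J$ be the supremum of $|\sum_B\xi_i|+Ch_uN(B)$ over boxes $B\subset U_u$ with $j$th side in $J^+$. By (4.6) and $h_u^2M\le1$,

$$\|1+O_J\|_{2S}^2\le CS^CMw/\bar w .$$

Condition on $\mathcal G_I$ and on the identities and positions of the observations in $J^+$. This determines $O_J$ and whether $J$ is bad. The other observations in the slab remain in uniformly random order.

Reveal $R$ observations of $A_u^I$ to the right of $J^+$, and then $R$ to the left. On $\Omega\cap\{\hat d_u\in J\}$, both walks stay above $-O_J$ by (c). Two applications of Lemma 4.4 bound the conditional probability of this event by $CS^2(1+O_J)^2/M$. Hölder's inequality gives

$$Q^n(\Omega,\ \hat d_u\in J,\ J\text{ is bad})\le CS^C\,\frac w{\bar w}\,Q^n(J\text{ is bad})^{1-1/S}.$$

There are $\bar w/w$ intervals of length $w$. By (4.9), the sum over all intervals and lengths is at most

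$$CS^C\big[\exp\{L-y/(2\sigma^2)+C\sqrt y\}+e^{-c\sqrt S}\big]\le e^{-c'\sqrt S},$$

because $y-2\sigma^2L\ge cy^{0.55}$. Summing over the triples proves (i).

*Step 4: the lower bound.* Now take $u=k-1$ and $y=2\sigma^2L-L^{0.55}$, and put $R_0=\lfloor\sqrt R\rfloor$. Condition on $\mathcal G_I$. We may assume that the slab holds between $9R$ and $CM$ observations of $A_u^I$, with the moments given in (b).

Fix the rank of $\hat d_u$ in the slab, the sign $e$, and the side on which $A_k$ lies. There are $O(M)$ choices. Let $V_r$ be the walk in (c) going into $A_k$.

The split that cuts off the first $r$ observations has gain at least $r(\bar Y_B-\bar Y_{A_k})^2$. Also $|\bar Y_{A_k}-f(x)|\le Ch_k$ and $h_uR_0\le C$. So, if (ii) fails on $\Omega$, then

$$0\le V_r\le\sqrt{yr}+C\qquad(r\le R_0).\tag{4.10}$$

Let $r_i=\lceil L\rceil^i$, and keep the indices with $\sqrt{R_0}\le r_{i-1}<r_i\le R_0$. There are at least $c\log n/\log L$ of them. The inequalities (4.10) imply the event

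$$\mathcal D=\{V_{r_i}-V_{r_{i-1}}\le\sqrt{yr_i}+C\text{ for all these }i\}.$$

The population has at least $R_0^2$ members. Hence any event for the first $R_0$ draws has at most twice the probability that it has under sampling with replacement. Under the latter the blocks are independent. By (b) and the Berry–Esseen theorem, each block violates its bound with probability at least

$$P\{N(0,1)>\sqrt y/\sigma+CL^{-1/2}\}-Cn^{-c}\ge e^{\sqrt L}/\log n .$$

Thus $\mathcal D$ has probability at most $e^{-L}$.

Harris's inequality [10] states that an increasing and a decreasing event in independent real variables are nonpositively correlated. Nonnegativity of the walk is increasing, and $\mathcal D$ is decreasing. With Lemma 4.4, this bounds the probability of (4.10) by $CSR_0^{-1/2}e^{-L}$.

Return to sampling without replacement. On $\Omega$, the next $R$ steps are tame and the walk stays nonnegative, starting from a height at most $C\sqrt{yR_0}$. Lemma 4.4 gives a factor $CS(yR_0/M)^{1/2}$. The $R$ steps on the other side of $\hat d_u$ give a further factor $CSM^{-1/2}$. Multiplying these bounds and summing over the $O(M)$ choices gives $CS^3\sqrt y\,e^{-L}$. Since $S\asymp L$, summing over $j$ and $I$ proves (ii). $\square$

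### 4.4. Ties and the limit law

Let $\hat C(A,j)$ be the largest empirical gain among the edge splits on coordinate $j$ and all splits on other coordinates. A *near tie* at depth $k$ is the event that $\Gamma_k$ holds and, for some $j$,

$$|\hat G(A_k,j,d(A_k,j))-\hat C(A_k,j)|\le S_k^{0.45}.$$

LEMMA 4.6. *If $k\to\infty$ with $k\in\mathcal K$, the probability of a near tie at depth $k$ tends to zero.*

PROOF. Fix $j$. Given $x$, choose a bounded number of intervals $I$ of length $ch$ with the following property. For every regular $A\ni x$, one of them lies in the middle half of the $j$th side and has $d=d(A,j)$ in its middle third. By Lemma 4.3, it suffices to fix $I$ and treat $A=A_k^I$ when it is in this position.

Then $\hat C(A,j)$ is $\mathcal G_I$-measurable. On $E_k$, (4.1) shows that $\hat G(A,j,d)$ differs from a $\mathcal G_I$-measurable variable by

$$2\Delta\sum_{X_i\in A,\ X_{ij}\in I}(Y_i-\bar\mu)1\{X_{ij}\le d\}+O(\Lambda^4).$$

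The indicators are conditionally independent. By the total variation bound in Lemma 4.3 and Markov's inequality, all but $o_p(nh^p)$ of them have success probabilities in $[1/6,5/6]$. The second and fourth moment bounds in $E_k$ show that at least $cnh^p$ of the weights satisfy $|Y_i-\bar\mu|\ge c$.

By the Kolmogorov–Rogozin inequality, a sum of independent variables that includes $m$ such terms lies in a given interval of length $\lambda\ge1$ with probability at most $C\lambda/\sqrt m$. Since $|\Delta|\asymp h$, the probability of a near tie is at most $CS^{0.45}/(h\sqrt{nh^p})+o(1)=CS^{-0.05}+o(1)$. $\square$

PROOF OF THEOREM 3.1(i). By Lemmas 4.2(i) and 4.5(ii) and the choice of $c_2$, we have $\kappa_n\in\mathcal K$ on $\{X_0\in\mathcal X\}$, except with probability $o(1)$. We may therefore assume that $k\in\mathcal K$.

Fix $j$. Let $\Phi=\Phi_n$ be any measurable set of paths $(x,A_0,\dots,A_k)$ with $x\in\mathcal X$ and good splits. Let $F$ be the event that the actual path is in $\Phi$ and its split at depth $k$ is an inner split on $j$. We show that, for every closed half-line $H$,

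$$P(Z_{n,k}\in H,\ F)\le P(Z\in H)P(F)+o(1).\tag{4.11}$$

Using half-lines in both directions turns this into an equality. Since $\Phi_n$ is arbitrary and $\Psi$ is continuous, (4.8) then gives the assertion.

*Step 1: replacing the selection event.* Put $K=\Lambda^4$. Consider the intervals $J=((i-1)K\delta,(i+2)K\delta]$ contained in the $j$th side of $U_k$. Let $F_J\in\mathcal G_J$ be the event that the following three conditions hold:

- the $J$-restricted path lies in $\Phi$;
- $d(A_k^J,j)$ lies in the middle third of $J$;
- $\hat G(A_k^J,j,\inf J)>\hat C(A_k^J,j)$.

Let $\mathcal A_J$ be the event that the restricted and actual paths agree through $A_k$. The events $F_J\cap\mathcal A_J$ are disjoint. On $E_k$, in the absence of a near tie, their union equals $F$ by Lemmas 4.2(iii) and 4.3(i). We claim that

$$\sum_JP(F_J\setminus\mathcal A_J)\to0.\tag{4.12}$$

On $F_J\setminus\mathcal A_J$, the paths first make different splits at some depth $u<k$. Then $\Gamma_u$ holds, $j_u=j$ and $\hat d_u\in J$. For each $u$ this can happen for at most three intervals $J$, and by (4.5) it happens with probability at most $Ch_k/h_u$. It therefore suffices to show that its probability tends to zero for each fixed value of $k-u$.

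Work on $E_u$. The interval $J$ is at distance at least $ch_k$ from both ends of the $j$th side of $A_k^J$. Hence $\hat d_u$ is an inner split of $A_u$, and it lies within $\Lambda_u\delta_u$ of $d(A_u,j)$.

The restricted split at depth $u$ is good. If it used coordinate $j$, it would lie within $Ch_uS_u^{-1/8}=o(h_k)$ of $d(A_u,j)$. It would then be interior to the $j$th side of its own descendant $A_k^J$, which is impossible. So it uses another coordinate, and

$$\hat G(A_u,j,\inf J)\le\hat C(A_u,j)\le\hat G(A_u,j,\hat d_u).$$

By Lemma 4.2(iii), this is a near tie at depth $u$. Lemma 4.6 proves (4.12). In particular, $\sum_JP(F_J)=P(F)+o(1)$.

*Step 2: the local process.* For each $J$, use Lemma 4.3 at depth $k$ to couple $X_i$ with $X_i'$, independently over $i$, as follows. Only the $j$th coordinate of observations in $D$ may change. Given $\mathcal G_J$, the new coordinates are independent and uniform on $J$. Finally, $P(X_i\ne X_i')\le C\operatorname{vol}(D)|J|$.

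By the Cauchy–Schwarz inequality, each fixed moment of $(1+|Y|)1\{X\ne X'\}$ is at most $C\operatorname{vol}(D)|J|^{1/2}$. Also $n\operatorname{vol}(D)\le CK\delta^{-2}$, and there are $O(S^{1/3})$ intervals $J$. Apply (4.4) with large $r$. With probability tending to one, for all $J$, all boxes $B\subset D$ and $l=0,1$,

$$\delta\,\big|\nu\big(Y^l\{1_B(X)-1_B(X')\}\big)\big|\le\Lambda(\delta+K^{3/4}\delta^{1/4}).\tag{4.13}$$

The right side tends to zero because $\delta\le S^{-1/3}$.

On $F_J$, put $A=A_k^J$, $d=d(A,j)$ and $\eta_i=Y_i-\bar\mu$. Summing over the observations of $A$ in the slab, define for $|z|\le K$

$$W_n(z)=\delta\sum_i\eta_i\Big(1\{X_{ij}'\le d+z\delta\}-1\{X_{ij}'\le d\}-\frac z{3K}\Big).$$

On $E_k$, we have $\delta|\nu((Y-\bar\mu)1_{A\cap D})|\le C\Lambda\sqrt K=o(K)$. Together with (4.13), this gives $\delta\nu(g_{d+z\delta})=W_n(z)+o(1+|z|)$ uniformly. The right side of (4.7) is therefore

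$$\frac{2\Delta}hW_n(z)-\frac{P(A)\beta^2}{4h^p}z^2+o(1+z^2),\tag{4.14}$$

with a deterministic bound on the remainder. The event $E_k$ also implies the $\mathcal G_J$-measurable conditions

$$\frac{\delta^2}{3K}\sum_i\eta_i^2=v(1+o(1)),\qquad\frac{\delta^2}K\sum_i\eta_i^4\le C,\qquad\text{where }v=\frac{\sigma^2P(A)}{\ell h^{p-1}}\asymp1 .$$

Condition on $\mathcal G_J$ and assume these conditions. The covariance of $v^{-1/2}W_n$ converges to that of $W$, and the Lyapunov sums are $O(\delta^2)$ on compact sets. The index class consists of intervals. The central limit theorem for independent processes [14, Theorem 2.11.1] therefore gives $v^{-1/2}W_n\to_dW$ uniformly on compact sets.

Symmetrization and Doob's inequality give $E(\sup_{|z|\le r}W_n^2\mid\mathcal G_J)\le Cr$. Hence $\sup_z|W_n(z)|/(1+|z|)$ is conditionally tight. It follows that maximizers of (4.14) are tight and converge to the unique maximizer of the limit, uniformly over remainders satisfying the bound. The convergence is uniform in $J$ and in the conditioning, as one sees by passing to subsequences along which the coefficients converge.

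By Brownian scaling and Lemma 4.1, the maximizing $z\delta$ is asymptotically $Z$ times

$$\delta\left\{\frac{4\Delta^2v/h^2}{(P(A)\beta^2/4h^p)^2}\right\}^{1/3}=(1+o(1))\,\ell\left\{\frac{\sigma^2}{nG(A,j,d)}\right\}^{1/3}.$$

On $F\cap F_J\cap\mathcal A_J\cap E_k$, Lemma 4.2 shows that $\hat d_k$ is within $\Lambda\delta$ of $d$, and that $T_k=(1+o(1))nG(A,j,d)/\sigma^2$. The events $E_k^c$, a near tie, and the failure of (4.13) do not depend on $J$, so they are discarded only once. We obtain

$$P(Z_{n,k}\in H,\ F)\le\{P(Z\in H)+o(1)\}\sum_JP(F_J)+o(1).$$

Step 1 now gives (4.11). $\square$

PROOF OF THEOREM 3.1(ii). We first show that, with probability tending to one,

$$|nG^*(A_k)-2\sigma^2L|>L^{0.6}\quad\text{for every }k\in\mathcal K\text{ for which }\Gamma_k\text{ holds}.\tag{4.15}$$

Only the boundedly many depths with $S_k\asymp L$ need attention. At these depths $h\le n^{-c}$, and Lemma 4.1 gives

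$$G^*(A_k)=(1+O(h))\,\frac{q(x)\operatorname{vol}(A_k)}{16}\max_j\{\partial_jf(x)\ell_j(A_k)\}^2,$$

where the $\ell_j(A_k)$ are the side lengths.

Given $\mathcal F_{k-1}$, only the side just split has unknown length. The logarithm of the leading expression increases with slope at least one in the logarithm of that length. Failure of (4.15) therefore confines $\hat d_{k-1}$ to two $\mathcal F_{k-1}$-measurable intervals, one for each child. Their lengths are $O(hL^{-0.4})=o(\delta_{k-1})$. By part (i) at depth $k-1$, with the scale found in its proof, this has probability $o(1)$. This proves (4.15).

Now work on the event where $X_0\in\mathcal X$, all $E_k$ hold, and (4.15) and the conclusions of Lemma 4.5 hold. Suppose that $k\in\mathcal K$, $k<\tau_n$ and $\Gamma_k$ holds. Then

$$nG^*(A_k)\ge\max(2\sigma^2L+L^{0.6},\ 2c_1S_k).$$

The best inner gain is at least $nG^*(A_k)-CS_k^{0.51}$, which exceeds the bound in Lemma 4.5(i). The selected split is therefore inner and good, so $\Gamma_{k+1}$ holds.

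By induction and the choice of $c_2$, we have $\tau_n\in\mathcal K$ and $\Gamma_{\tau_n}$ holds. Consequently $S_{\tau_n}\asymp L$. At depth $\tau_n$, every inner gain is at most $2\sigma^2L-L^{0.6}+CL^{0.51}$. By Lemma 4.5(ii), some split has a larger gain. The selected split is thus an edge split, and $\kappa_n=\tau_n$.

Finally, $S_{\tau_n}\asymp L$ means that $\tau_n=\frac p{p+2}\log_2(n/L)+O(1)$, with a constant depending on $c_0$. Letting $c_0\to0$ completes the proof. $\square$
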